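\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\lm}{\lambda}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\title[Eigenvalue sequences of complex potentials]{A characterization of the eigenvalue sequences of Schr\"odinger operators with complex short-range potentials}
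\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sequences occur as the discrete spectrum of $-\Delta+V$ on $L^2(\R^d)$, $d\geq2$, with complex $V\in L^q(\R^d)$, $d/2<q<d^2/(2d-1)$. They are exactly the bounded sequences that satisfy a Blaschke condition and a Carleson condition. Each of them is realized, with multiplicities and without further discrete eigenvalues, by smooth potentials with arbitrarily fast power decay. Away from the origin the same characterization holds for $q\leq(d+1)/2$, and for $q<d$ if $V$ has a radial majorant in $L^q$. We also prove a conjecture of Cuenin and Keedle-Isack on radial potentials.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $d\geq2$ and let $V\in L^q(\R^d)$, $d/2<q<\infty$, be complex-valued. Outside $[0,\infty)$ the spectrum of $-\Delta+V$ is discrete. We list its points as $(z_j)$, repeated according to algebraic multiplicity, and call this list the \emph{eigenvalue sequence} of $V$. We ask which sequences arise in this way.

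\subsection{Known restrictions}
The eigenvalue sequence is bounded if $q\leq(d+1)/2$, by Frank \cite{F1}. Frank--Simon \cite{FSi} proved the same under the assumption
\begin{align}\label{mixed}
\int_0^\infty\sup_{\omega\in\mathbb S^{d-1}}|V(r\omega)|^q\,r^{d-1}\rd r<\infty,\qquad d/2<q<d.
\end{align}
For $q\leq(d+1)/2$, Frank--Sabin \cite{FSa} showed that eigenvalues converging to a positive energy have summable imaginary parts. For $q<d^2/(2d-1)$ they obtained the Blaschke condition
\begin{align}\label{B}
\sum_j\frac{\dist(z_j,[0,\infty))}{|z_j|^{1/2}}<\infty.
\end{align}
Cuenin--Keedle-Isack \cite{CK} extended the summability at positive energies to radial potentials with $q<d$. They conjectured that their bound fails if $\dist(z_j,[0,\infty))$ is raised to a power $\beta<1$. For long-range potentials, see \cite{F3}.

\subsection{Known examples}
Pavlov \cite{Pa} constructed half-line operators, with a rapidly decaying real potential and a complex boundary condition, whose eigenvalues accumulate at a positive energy. He also related limit sets of eigenvalues to Carleson's uniqueness theorem \cite{Ca}. Egorova--Golinskii \cite{EG} developed this for Jacobi matrices. In higher dimensions, eigenvalues may accumulate at all points of $[0,\infty)$ if $q>d$ (B\"ogli \cite{Bo}), and even if $q>(d+1)/2$ (B\"ogli--Cuenin \cite{BC}). For $q>d$, Cuenin \cite{Cu} placed eigenvalues close to the points of a given sequence satisfying a summability condition. Belov--Gubkin \cite{BG} prescribed subsets of the resonances on the half-line. These constructions give sufficient conditions, and to our knowledge none of them matches a necessary condition for $L^q$ potentials.

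\subsection{Main results}
We show that there is exactly one restriction besides boundedness and \eqref{B}.

\begin{definition}
A finite or infinite sequence $(z_j)$ in $\C\setminus[0,\infty)$, with repetitions allowed, is \emph{admissible} if it is bounded and satisfies \eqref{B} and
\begin{align}\label{C}
\int_0^\infty\log_+\frac1{\inf_j|E-z_j|}\,\frac{\mathrm dE}{\sqrt E}<\infty.
\end{align}
\end{definition}

\begin{theorem}\label{main}
Let $d\geq2$ and $d/2<q<d^2/(2d-1)$. For a sequence $(z_j)$ in $\C\setminus[0,\infty)$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $(z_j)$ is the eigenvalue sequence of some $V\in L^q(\R^d)$.
\item For every $N$, $(z_j)$ is the eigenvalue sequence of some $V\in C^\infty(\R^d)$ with $|\partial^\alpha V(x)|\leq C_\alpha(1+|x|)^{-N}$ for all $\alpha$.
\item $(z_j)$ is admissible.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{away}
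Let $d\geq2$. Suppose that $V\in L^q(\R^d)$ with $d/2<q\leq(d+1)/2$, or that $V$ satisfies \eqref{mixed}. Then for every $\eps>0$ the eigenvalues with $|z_j|\geq\eps$ form an admissible sequence. Hence a sequence bounded away from $0$ is the eigenvalue sequence of a potential in any one of these classes if and only if it is admissible.
\end{theorem}

\begin{theorem}\label{radial}
Let $d\geq2$ and let $(z_j)$ be admissible, with $\im z_j\geq0$ and $\inf_j|z_j|>0$. Then for every $N$ there is a smooth radial $V=O(|x|^{-N})$ whose eigenvalue sequence contains $(z_j)$.
\end{theorem}

\begin{remark}
i) The sequence $z_j=1+\I y_j$ is admissible for every positive $(y_j)\in\ell^1$. So the accumulation rates at positive energies in \cite{FSa,CK} cannot be improved at all. Theorem \ref{radial} with $y_j=1/(j\log^2j)$ gives a radial $V$, lying in all $L^q$, with $\sum_j(\im z_j)^\beta=\infty$ for all $\beta<1$. This proves the conjecture in \cite[Remark 1 iv)]{CK}.

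\smallskip\noindent
ii) Summability is not sufficient, even with a single limit point. The sequence $z_j=1+1/\log j+\I/j^2$ violates \eqref{C}, so it is not contained in the spectrum for any $V$ as in Theorem \ref{away}.

\smallskip\noindent
iii) A compact set $S\subset[0,\infty)$ is the limit set of a sequence as in Theorem \ref{main} if and only if $\int_0^\infty\log_+(1/\dist(E,S))E^{-1/2}\rd E<\infty$. For sufficiency take $z_j=-(2^{-j}+\I\sqrt{E_j})^2$, where $(E_j)$ visits each point of a countable dense subset of $S$ infinitely often.

\smallskip\noindent
iv) A sequence of negative numbers is admissible if and only if $\sum_j|z_j|^{1/2}<\infty$. By contrast, real potentials as in (b), with $N>2$, have finitely many negative eigenvalues.

\smallskip\noindent
v) The exponent $(d+1)/2$ in Theorem \ref{away} is optimal by \cite{BC}. We do not characterize accumulation at $0$ for $q\geq d^2/(2d-1)$. In Theorem \ref{radial} we do not exclude additional eigenvalues.
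\end{remark}

Conditions \eqref{B} and \eqref{C} describe the zero sets of analytic functions with H\"older continuous, or smooth, boundary values (Taylor--Williams \cite{TW}). Their necessity therefore comes from boundary regularity of a perturbation determinant (Section \ref{S2}). The main work is the converse. In Section \ref{S3} we construct a compactly supported potential with no discrete eigenvalues and a highly degenerate threshold. In Sections \ref{S4} and \ref{S5} we show that every admissible sequence, after a dilation, bifurcates from this threshold.

\subsection*{Notation}
We write $z=-\ka^2$ with $\ka\in\Pi:=\{\re\ka>0\}$, and $Z=\{\ka_j\}$. Since $|t^2-z|=|\ka-\I t||\ka+\I t|$, a bounded sequence is admissible if and only if
\begin{align}\label{BC}
\sum_j\re\ka_j<\infty,\qquad\int_\R\log_+\frac1{\dist(\I t,Z)}\rd t<\infty.
\end{align}
Both $(-\Delta+\ka^2)^{-1}$ and its convolution kernel are denoted by $R_\ka$, with boundary values understood for $\ka\in\I\R$. We put $\theta=\ka\partial_\ka$, $\langle x\rangle=1+|x|$, $\langle f,g\rangle=\int fg$ (without conjugation) and $[f,g]=fg'-f'g$. Formulas for the Bessel functions $I_\lm,K_\lm$ are taken from \cite[Ch.~10]{DLMF}.

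\section{Necessity}\label{S2}

\subsection{H\"older continuity of the resolvent}
Let $p_0=2(d+1)/(d+3)$. For $|\ka|\asymp1$ the resolvent $R_\ka$ is uniformly bounded
\begin{enumerate}[(R1)]
\item from $L^p$ to $L^{p'}$ if $2d/(d+2)<p\leq p_0$ \cite{KRS,F1};
\item from $L^p$ to $L^{\tilde p}$ if $1/p-1/\tilde p=2/(d+1)$ and $p$ is close to $p_0$ \cite{Gu,KL};
\item from $L^p_rL^2_\omega$ to $L^{p'}_rL^2_\omega$ if $2d/(d+2)<p<2d/(d+1)$ \cite[Theorem 4.3]{FSi}, where $L^p_rL^2_\omega=L^p(r^{d-1}\mathrm dr;L^2(\mathbb S^{d-1}))$.
\end{enumerate}

\begin{lemma}\label{Holder}
In the norms of {\rm(R1)} with $p<p_0$, and of {\rm(R3)}, there is $\gamma>0$ such that $\|R_\ka-R_{\ka'}\|\lesssim|\ka-\ka'|^\gamma$ for $\ka,\ka'\in\Pi$ of modulus $\asymp1$.
\end{lemma}

\begin{proof}
Split the kernel at $|x|=1$. The inner part and its $\ka$-derivative are bounded by Young's inequality. By Cauchy's estimate, the derivative of the outer part is $O(1/\re\ka)$ in the norm with a slightly larger $p$. From $L^1$ to $L^\infty$ its norm is $\lesssim\sup_{r\geq1}r^{(3-d)/2}\e^{-r\re\ka}\lesssim(\re\ka)^{-1/2}$. Interpolation gives $\|\partial_\ka R_\ka\|\lesssim(\re\ka)^{\gamma-1}$, which implies the claim.
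\end{proof}

\subsection{Proof of Theorem \ref{away} and of (a)$\Rightarrow$(c)}
Let $\det=\det_{\lceil r\rceil}$ be the regularized determinant, so that $\log|\det(1+K)|\lesssim\|K\|_{\mathfrak S^r}^r$. If $1+K'$ has a kernel, then
\begin{align}\label{det}
|\det(1+K)|\leq\min(1,\|K-K'\|)\exp\big(C+C\|K\|^r_{\mathfrak S^r}\big).
\end{align}
Indeed, let $E$ be $K'-K$ composed with the orthogonal projection onto a kernel vector. Then $\det(1+K+\zeta E/\|E\|)$ vanishes at $\zeta=\|E\|$, and Schwarz's lemma in $|\zeta|\leq2$ applies.

It suffices to find a bounded analytic $D\not\equiv0$, on a half-annulus or half-disc in $\Pi$, which vanishes at the relevant $\ka_j$ with their multiplicities and satisfies
\begin{align}\label{Dsmall}
|D(\ka)|\lesssim\dist(\ka,Z)^\gamma.
\end{align}
Then \eqref{BC} follows from the Blaschke condition and the local integrability of $\log|D(\I t)|$. For the equality of multiplicities below, see \cite{F3,BEG}.

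For Theorem \ref{away}, fix a large half-annulus. Write $V=V_0+V_1$, with $V_0$ bounded and supported in a ball $B$, and $V_1$ small in the given norm. Define $p$ by $1/p-1/p'=1/q$, except that for $L^{(d+1)/2}$ we take $p$ slightly below $p_0$. By (R1)--(R3), $V_1R_\ka$ is small on $L^p$, respectively $L^p_rL^2_\omega$. The resolvent $R^1_\ka=R_\ka(1+V_1R_\ka)^{-1}$ satisfies
\[
R^1_\ka-R^1_{\ka'}=(1+R_\ka V_1)^{-1}(R_\ka-R_{\ka'})(1+V_1R_{\ka'})^{-1}.
\]
So $K(\ka)=V_0R^1_\ka\mathbf 1_B$ is H\"older continuous on $L^2$, by Lemma \ref{Holder}. Moreover $R^1_\ka\mathbf 1_B$ is uniformly bounded from $L^2$ to $W^{2,p}_{\rm loc}\subset H^1_{\rm loc}$, so $K$ is bounded in $\mathfrak S^{d+1}$. By \eqref{det}, $D=\det(1+K)$ satisfies \eqref{Dsmall}. The sufficiency part of Theorem \ref{away} is contained in Theorem \ref{main}.

For (a)$\Rightarrow$(c), let $K=\sqrt VR_\ka\sqrt{|V|}$. Then $\|K\|_{\mathfrak S^r}\lesssim|\ka|^{d/q-2}$. For $d\geq3$ this is \cite[Theorem 12]{FSa}, with $r=(d-1)q/(d-q)$. For $d=2$ it holds with $r=2$, by $|R_\ka(x)|\lesssim|\ka x|^{2/q-2}$ and the Hardy--Littlewood--Sobolev inequality. The assumption on $q$ means that we can choose $r(2-d/q)<\tau<1$. Put $D=\exp(-\ka^{-\tau})\det(1+K)$. By scaling, the H\"older constant of $K$ grows at most like a power of $1/|\ka|$. Hence \eqref{det} gives \eqref{Dsmall} on every half-disc. \qed

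\medskip
Since (b)$\Rightarrow$(a) is trivial, it remains to prove (c)$\Rightarrow$(b) and Theorem \ref{radial}.

\section{A potential with a degenerate threshold}\label{S3}

Fix an even integer $n\geq\max(N,d+2)$ and an integer $m\geq n$. Put
\[
\nu_\ell=\ell+\tfrac{d-2}2,\qquad\nu=\nu_m,\qquad s=\lceil\nu\rceil,\qquad
L(\ka)=\begin{cases}\ka^{2\nu},&d\text{ odd},\\ \ka^{2\nu}\log\ka,&d\text{ even}.\end{cases}
\]
A function of $\ka$ is \emph{$L$-analytic} if near $0$ it is a holomorphic function of the two variables $(a,b)=(\ka^2,L(\ka))$. A function on $\R^d$ has \emph{frequency} $j$ if it depends on the polar angle $\vartheta$ of $(x_1,x_2)$ like $\e^{\I j\vartheta}$. Let $Y_{\pm j}(\omega)=(\omega_1\pm\I\omega_2)^j$. For $\ka\in\overline\Pi$, a \emph{$\ka$-mode} of $V$ is a bounded solution $\psi\neq0$ of $\psi=-R_\ka V\psi$. If $d=2$ and $\ka=0$, we mean a bounded solution $\psi\ne0$ of $\Delta\psi=V\psi$.

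\begin{proposition}\label{core}
There is $U_0\in C_c^\infty(\R^d)$, invariant under orthogonal maps of $(x_1,x_2)$, with the following properties.
\begin{enumerate}[\rm(i)]
\item $U_0$ has no $\ka$-modes for $\ka\in\overline\Pi\setminus\{0\}$.
\item Its $0$-modes are spanned by functions $\psi_\pm$ of frequency $\pm m$, with leading term $|x|^{2-d-m}Y_{\pm m}$ at infinity.
\item On functions of frequency $\pm m$ in $L^2(B)$, where $B$ is a ball about $0$ containing the support, $\|(1+R_\ka U_0)^{-1}\|\gtrsim1/|L(\ka)|$ as $\ka\to0$.
\end{enumerate}
\end{proposition}

The idea is to use a potential $c/|x|^2$ whose coupling $c$ moves slowly, as a function of $\log|x|$, along a loop in $\C$. In degree $m$ this turns the Bessel index $\nu$ into $-\nu$.

\subsection{Radial equations}
For a radial potential $u$ the equation in degree $\ell$ is
\[
-y''+\big((\nu_\ell^2-\tfrac14)r^{-2}+u+\ka^2\big)y=0.
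\]
If $u=c/r^2$ and $\lm^2=\nu_\ell^2+c$, it has the solutions
\[
\phi_\lm=r^{1/2}\ka^{-\lm}I_\lm(\ka r),\qquad e_\lm=r^{1/2}\ka^\lm K_\lm(\ka r),\qquad[e_\lm,\phi_\lm]=1.
\]
Here $\phi_\lm$ is entire in $\lm$ and $a=\ka^2$, and
\begin{align}\label{prod}
\phi_\lm\phi_{\lm'}=r\sum_{j\geq0}\frac{(\lm+\lm'+j+1)_j\,(r/2)^{\lm+\lm'+2j}}{j!\,\Gamma(\lm+j+1)\Gamma(\lm'+j+1)}\,a^j.
\end{align}
For $\ell\geq m$ we have
\begin{align}\label{split}
e_{\nu_\ell}=e^0_{\nu_\ell}+c_\ell\,a^{\ell-m}L(\ka)\,\phi_{\nu_\ell},
\end{align}
where $e^0_{\nu_\ell}$ is a solution that is entire in $a$. The constant is $c_\ell=\pm\pi/2$ for odd $d$ and $c_\ell=(-1)^{\nu_\ell+1}$ for even $d$.

Let $\mathcal P$ be the polygonal path $\nu+1\to1+\I\to-1-\I\to-\nu$, and $c(\mu)=\mu^2-\nu^2$. For $\mu\in\mathcal P$ let $\lm_\ell(\mu)$ be the square root of $\nu_\ell^2+c(\mu)$ in the closed first quadrant. Its real part is positive if $\mu\neq0,-\nu$. Put $C_0=1+\max_{\mathcal P}|c|$, and fix $\ell_0>m$ with $\nu_{\ell_0}^2-\frac14\geq16C_0^2$.

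High degrees are harmless, because the free Green operator $G_\ell$ in degree $\ell>\ell_0$ satisfies
\begin{align}\label{high}
\|r^{-1}G_\ell\,r^{-1}\|\leq(\nu_\ell^2-\tfrac14)^{-1/2}\leq(4C_0)^{-1},\qquad\ka\in\overline\Pi.
\end{align}
To see this we use a multiplier as in \cite{BPST}. By the maximum principle we may take $\ka\in\I\R$. For $f\in C_c^\infty(0,\infty)$, the function $y=\e^{\ka r}G_\ell f$ solves $-y''+2\ka y'+(\nu_\ell^2-\frac14)y/r^2=\e^{\ka r}f$. Multiplying by $2r\bar y'$ and integrating the real part gives
\[
\|y'\|^2+(\nu_\ell^2-\tfrac14)\|y/r\|^2\leq2\|rf\|\|y'\|,
\]
and \eqref{high} follows.

A \emph{link} is a smooth function $u$ on $(0,\infty)$ with $|u|\leq C_0/r^2$, such that $r^2u$ is constant near $0$ and near $\infty$. Given a degree and corresponding roots $\lm^0,\lm$ at the two ends, let $\varphi$ be the solution with
\[
\varphi=\phi_{\lm^0}\ \text{ near }0,\qquad\varphi=\alpha(\ka)\phi_\lm+\beta(\ka)e_\lm\ \text{ near }\infty.
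\]
We say that $u$ \emph{carries} $\lm^0$ to $\lm$ if $\alpha$ extends continuously and without zeros to $\overline\Pi$, and $\ka^{2\lm}\beta\to0$ as $\ka\to0$. The Volterra equation for $\varphi$ gives $\ka^{\lm^0-\lm}\alpha\to1$ and $|\ka^{\lm^0+\lm}\beta|\lesssim\e^{C\re\ka}$ at infinity. So in this case
\begin{align}\label{tau}
|\ka^{2\lm}\beta/\alpha|\lesssim\e^{C\re\ka}\quad\text{in }\overline\Pi.
\end{align}

Let $\mathcal H_m$ be the space of spherical harmonics of degree $m$. Fix $\lm_*=(1+\I)\delta_*$ with $0<\delta_*<1/(4\dim\mathcal H_m)$. Put $c_*=c(\lm_*)$ and $\lm_\ell=\lm_\ell(\lm_*)$, so that $\lm_m=\lm_*$.

\begin{lemma}\label{links}
There are links $u_1,u_2$ with the following properties in the degrees $\ell\leq\ell_0$.
\begin{enumerate}[\rm(a)]
\item $u_1$ vanishes near $0$ and equals $c_*/r^2$ for $r\geq1$. It carries $\nu_\ell$ to $\lm_\ell$ for $\ell\neq m$. In degree $m$ it carries $\nu$ to $-\lm_*$, with $\beta=O(a^s)$.
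\item $u_2$ equals $c_*/r^2$ for $r\leq2$ and vanishes near $\infty$. Let $\tilde e_\ell$ be the solution equal to $e_{\nu_\ell}$ near $\infty$, and for $r\leq2$ put $\alpha_\ell=[\tilde e_\ell,\phi_{\lm_\ell}]$ and $\alpha_-=[\tilde e_m,\phi_{-\lm_*}]$. These Wronskians have no zeros in $\overline\Pi\setminus\{0\}$, and $\tilde e_\ell/\alpha_\ell$ is continuous at $\ka=0$. Near $0$ we have $|\alpha_-|\asymp|L|$ and $\alpha_-|_{b=0}=O(a^s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: moving along $\mathcal P$.} Let $u$ be a link equal to $c(\mu)/r^2$ near $\infty$. Suppose that it carries given initial roots to the \emph{ordinary} roots $\lm_\ell(\mu)$, $\ell\neq m$, and in degree $m$ to the \emph{special} root $\mu$. When constructing $u_2$ we also follow the ordinary root $\lm_m(\mu)=-\mu$. Let $\mu'\in\mathcal P\setminus\{0\}$ with $|\mu'-\mu|\leq\delta$. We construct such a link for $\mu'$, where $\delta>0$ can be chosen uniformly for $\mu$ away from $-\nu$. Write $\lm,\lm'$ for corresponding roots at $\mu,\mu'$.

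First replace $u$ by $\eps^{-2}u(r/\eps)$. For $r\geq1$, $\varphi$ becomes a constant multiple of
\begin{align}\label{resc}
\big(\alpha(\eps\ka)\phi_\lm+\eps^{2\lm}\beta(\eps\ka)e_\lm\big)/\alpha(0).
\end{align}
As $\eps\to0$ this tends to $\phi_\lm$ for $|\ka|=1$. Being entire in $a$, it does so uniformly for $|a|\leq1$. We choose $\eps$ last, so that this error is negligible. Next replace the potential on $r\geq1$ by
\[
\big(c(\mu)+(c(\mu')-c(\mu))\chi(r)\big)r^{-2}+v(r),\qquad v\in C_c^\infty(1,2),
\]
where $\chi$ increases smoothly from $0$ to $1$ in $(1,2)$. Let $\alpha',\beta'$ be the new coefficients.

For the special root, the derivative of $\beta'$ in $v$ at the unperturbed point is $-\int v\phi_\mu^2$. By \eqref{prod} the Taylor coefficients of $\phi_\mu^2$ in $a$ are linearly independent functions of $r$, since $2\mu$ is not a negative integer. The implicit function theorem gives $v=O(\delta)$ with $\beta'=O(a^s)$.

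Let $|\ka|\leq1$. The Cauchy data of $\varphi$ at $r=2$ are those of $\phi_{\lm'}$, up to $O(\delta)$. For ordinary roots $e_{\lm'}$ is uniformly bounded and is continuous at $\ka=0$. Hence $\alpha'=[e_{\lm'},\varphi]=1+O(\delta)$. For the special root, Schwarz's lemma gives $\beta'=O(\delta a^s)$, so the data are $(1+O(\delta))\phi_{\mu'}+O(\delta a^s)$. Since $\re\mu'>-s$, the function $a^se_{\mu'}$ is uniformly bounded and tends to $0$ with $\ka$. Again $\alpha'=1+O(\delta)$. In both cases $\alpha'$ is continuous and $\ka^{2\lm'}\beta'\to0$.

Let $|\ka|\geq1$. The new potential differs from $c(\mu)/r^2$ by $O(\delta)$ in $L^1(1,\infty)$. So the solution equal to $\ka^{\lm-\lm'}e_{\lm'}$ for $r\geq2$ agrees with $e_\lm$ at $r=1$ up to a relative error $O(\delta/|\ka|)$. Its Wronskian with \eqref{resc} is $\alpha(\eps\ka)/\alpha(0)$ times
\[
1+O(\delta)+O\big(|\ka|^{-1}\e^{-2\re\ka}\,|(\eps\ka)^{2\lm}(\beta/\alpha)(\eps\ka)|\big).
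\]
By \eqref{tau} the last term tends to $0$ uniformly as $\eps\to0$. Thus $\alpha'$ has no zeros.

\emph{Step 2: the endpoint.} Let $\mu'=-\nu$ and $\mu=-\nu+\delta'\in\mathcal P$, with $|\delta'|=\delta$ small. The argument of $\delta'$ is a fixed number in $(-\pi/2,0)$. Step 1 applies unchanged for $|\ka|\geq1$, and to ordinary roots with $\nu_\ell>0$.

For the special root, the first $s$ Taylor coefficients of $\Gamma(1+\mu)\phi_\mu$ are holomorphic at $\mu=-\nu$. There they agree with those of a multiple of $e^0_\nu$. The first $s$ coefficients of its square remain independent, because $(j+1-2\nu)_j\neq0$ for $j<\nu$. Hence we can choose $v=O(\delta)$ with $[e^0_\nu,\varphi]=O(a^s)$. By \eqref{split},
\[
\alpha_-=[e^0_\nu,\varphi]+c_mL\,[\phi_\nu,\varphi]
\]
up to a constant factor, where $\varphi=\phi_{-\nu}+O(\delta)$ and $[e_\nu,\phi_{-\nu}]=\ka^{2\nu}$. For odd $d$, Schwarz's lemma gives $\alpha_-=\ka^{2\nu}(1+O(\delta))$ in $|\ka|\leq1$.

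For even $d$ we have $\phi_{-\nu}=a^\nu\phi_\nu$, so $[e_\nu^0,\varphi]=a^\nu(1+O(\delta))$ and $[\phi_\nu,\varphi]=O(\delta)$. At $a=0$, $\varphi=(1+O(\delta))2^\nu r^{1/2-\nu}/\Gamma(1+\mu)$, which gives $c_m[\phi_\nu,\varphi]=-2\delta'(1+O(\delta))$. Therefore
\[
\alpha_-=\ka^{2\nu}\Big(1+O(\delta)+2\delta'(1+O(\delta))\log\frac1{|\ka|}\Big),\qquad|\ka|\leq1,
\]
and the bracket has positive real part.

There remains the case $d=2$, $\ell=0$. Here $\lm=\lm_0(\mu)$ has modulus $\asymp\delta^{1/2}$, and $\re\lm\gtrsim|\lm|$. From $\varphi=\phi_\lm+O(\delta)$ and $[r^{1/2},r^{1/2+\lm}]=\lm r^\lm$ we get in the same way
\[
\alpha_0=1+o(1)+\lm(1+o(1))\log\frac1{|\ka|}\qquad(\delta\to0).
\]
This has no zeros, and $\tilde e_0/\alpha_0$ is continuous at $0$.

\emph{Step 3: conclusion.} The link $c(\nu+1)\chi/r^2\geq0$ carries each $\nu_\ell$ to $\lm_\ell(\nu+1)$. Indeed, $\alpha\neq0$ in $\Pi$ by positivity, on $\I\R\setminus\{0\}$ because $\varphi$ is real, and at $0$ because $r^{-1/2}\varphi$ is positive and nondecreasing. Finitely many applications of Step 1, stepping over $\mu=0$, lead from $\nu+1$ to $-\lm_*$. This gives $u_1$. For $u_2$ we start from the link $c_*/r^2$ at $\mu=-\lm_*$ and finish with Step 2. Finally we rescale both links.
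\end{proof}

\subsection{Proof of Proposition \ref{core}}
Joining $u_1$ to $u_2$ would produce a $0$-mode for every element of $\mathcal H_m$. We remove all but two by a small non-radial term. Let
\[
h(\omega)=\sum_{i=3}^d\Big(\omega_i^2-\frac1{2m+d}\Big),
\]
and let $B$ be the compression of $h$ to $\mathcal H_m$. Homogeneous harmonic polynomials of degree $m$ satisfy
\[
(2m+d)\int_{\mathbb S^{d-1}}\omega_i^2|Y|^2=\int_{\mathbb S^{d-1}}|Y|^2+\frac1\nu\int_{\mathbb S^{d-1}}|\partial_iY|^2.
\]
So $B\geq0$, and its kernel is spanned by $Y_{\pm m}$. Fix $w\in C_c^\infty(1,2)$ with $\int wr^{1-2\lm_*}\rd r\neq0$, and set
\[
U_0=u^\eps(r)+W,\qquad W=\tau w(r)h(\omega),\qquad|\tau|=|\eps^{2\lm_*}|^{3/4}.
\]
Here $u^\eps=u_1$ for $r\leq1$ and $u^\eps(r)=\eps^2(u_2+v)(\eps r)$ for $r\geq1$. The argument of $\tau$ and a small $v\in C_c^\infty(1,2)$ will be chosen below. Put $\zeta=\ka/\eps$.

\emph{Reduction to degree $m$.} Let $\varphi_\ell$ be the regular solution for $u^\eps$. For $\ell\leq\ell_0$ the outgoing solution on $[1,2]$ is
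\[
e^\eps_\ell=e_{\lm_\ell}+\eps^{2\lm_\ell}\rho_\ell(\zeta)\phi_{\lm_\ell},\qquad|\rho_\ell(\zeta)|\lesssim\langle\zeta\rangle^{2\re\lm_\ell-1}\e^{-2\re\zeta}.
\]
This follows from Lemma \ref{links}(b) for bounded $\zeta$, and from the Volterra equation for large $\zeta$. As $\eps\to0$, the second term is small relative to the first, uniformly in $\ka$. By Lemma \ref{links}(a) and \eqref{high}, the Green operators of $u^\eps$ on $L^2(1,2)$ are therefore bounded uniformly in $\ka\in\overline\Pi$, $\ell\neq m$ and small $\eps$. The same holds for $\ell=m$ if $\ka$ stays away from $0$. Since $W\to0$, modes can exist along a sequence $\eps\to0$ only if $\ka\to0$.

For small $\ka$ and $1\leq r\leq2$ we have, after normalizing $\varphi_m$,
\[
\varphi_m=(1+O(a))\phi_{-\lm_*}+O(a^s)\phi_{\lm_*},\qquad
e_m^\eps=\frac{\pi}{2\sin\pi\lm_*}\big(\phi_{-\lm_*}-\eps^{2\lm_*}t(\zeta)\phi_{\lm_*}\big).
\]
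Here $t=\alpha_-/\alpha_m$ is computed for $u_2+v$, and $t(\zeta)\sim\zeta^{2\lm_*}$ at infinity.

Given $Y\in\mathcal H_m$, a Neumann series gives a unique solution $\psi$ of $(-\Delta+U_0+\ka^2)\psi=0$ that is outgoing in all degrees $\ell\neq m$ and has degree $m$ part $\varphi_mY$ for $r\leq1$. (In degree $m$ one uses the Volterra operator based at $r=1$.) It is a mode if and only if
\[
\mathcal MY:=[e^\eps_m,\varphi_m]Y+\int_1^2e_m^\eps\,(W\psi)_m\rd r=0.
\]
With a constant $\gamma\neq0$ we have, as $\eps,\ka\to0$,
\begin{align}\label{M}
\mathcal M=(1+O(a))\,\eps^{2\lm_*}t(\zeta)+O(\ka^{2s})+\tau(\gamma+o(1))B+O(\tau^2).
\end{align}
The term $O(\ka^{2s})$ is $o(\eps^{2\lm_*}t)$ if $|\zeta|\geq1$, and $O(\tau^2)$ otherwise. The matrix $\mathcal M$ preserves frequencies.

\emph{Frequencies other than $\pm m$.} Suppose that $\mathcal M$ is singular on these along a sequence $\eps\to0$. Then, along a subsequence, $\eps^{2\lm_*}t/\tau\to-\gamma b_i$, where $b_i$ is a positive eigenvalue of $B$. This forces $\zeta\to\infty$, and hence $\ka^{2\lm_*}/\tau\to-\gamma b_i$. But the set $\{\ka^{2\lm_*}:\ka\in\overline\Pi\}$ meets each circle about $0$ in an arc of angle $4\pi\delta_*<\pi/\dim\mathcal H_m$. We can thus choose $\arg\tau$ so that all the points $-\gamma b_i\tau$ have distance $\gtrsim|\tau|$ from this set. Then there are no such modes for small $\eps$.

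\emph{Frequencies $\pm m$.} Here $\Lambda=\eps^{-2\lm_*}\mathcal M$ is a scalar, the same for both signs. Since $\tau^2=o(\eps^{2\lm_*})$, \eqref{M} gives $\Lambda=(1+o(1))t(\zeta)+o(1)$. So its zeros satisfy $\zeta\to0$ as $\eps,v\to0$.

Only degrees $\ell\geq m$ are involved, so by \eqref{split} we may now treat $(a,b)=(\zeta^2,L(\zeta))$ as independent variables. The bounds above persist on a small fixed bidisc. For $\ell\leq\ell_0$ this holds because $\alpha_\ell(0,0)\neq0$. For $\ell>\ell_0$, $G_\ell$ changes by $c_\ell(b-L(\zeta))a^{\ell-m}\phi_{\nu_\ell}\otimes\phi_{\nu_\ell}$, which is uniformly small in the norm of \eqref{high} on the support of $u_2$. Thus $\Lambda$ is holomorphic in $(a,b,v)$, and $\Lambda\to t$ uniformly.

At $v=0$, $b=0$ and modulo $a^s$, the function $t$ vanishes, and its $v$-derivative is $\int v\phi_{-\lm_*}^2$ times an invertible power series. By \eqref{prod} this derivative is onto. Hence there is $v=v(\eps)\to0$ with $\Lambda|_{b=0}=O(a^s)$. For small $\zeta$ it follows that
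\[
\Lambda=t|_{v=0}+o(1)\big(|\zeta|^{2s}+|L(\zeta)|\big),
\]
so $|\Lambda|\asymp|L(\zeta)|$. Fixing $\eps$ small, we obtain (i) and (ii). For $Y=Y_{\pm m}$ the solution $\psi$ is outgoing up to a term $O(\Lambda)\phi_\nu Y$. Therefore $(1+R_\ka U_0)\psi=O(L)$ locally, which is (iii). \qed

\section{Estimates for the Born series}\label{S4}

We will perturb $U_0$ by a decaying tail and apply the open mapping theorem. This needs estimates that lose no decay, and that are accurate at $\ka=0$.

\subsection{Function spaces}
Let $\Omega=\{\ka\in\Pi:|\ka|<1\}$, $M=2\nu+n-1$ and $\cX=L^2((1,\infty),r^{2n}\mathrm dr)$. Let $\cY_0$ consist of the functions that are continuous on $\overline\Omega$ and holomorphic in $\Omega$, with
\[
\|f\|_{\cY_0}=\sup_\Omega|f|+\sum_{j\leq n}\big\||t|^{-M}\theta^jf(\I t)\big\|_{L^2(-1,1)}<\infty.
\]
Define $\cZ$ in the same way, without the weight $|t|^{-M}$. Let $\cJ$ be the span of the monomials $\ka^{2i}L^j$ with $j\in\{0,1\}$ and $2i+2\nu j\leq M-1$, and put $\cY=\cJ\oplus\cY_0$.

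For an $L$-analytic $f$, let $f_\cJ$ be the part of its Taylor series formed by these monomials. Since $n$ is even and $4\nu>M$, we have $\theta^j(f-f_\cJ)=O(\ka^M)$ near $0$.

\subsection{Kernel bounds}
The \emph{sector} is the space of functions whose frequencies are odd multiples of $m$. If $\varrho$ is the rotation by $\pi/m$ in $(x_1,x_2)$, then $R_\ka$ acts on the sector with kernel
\[
G_\ka(x,y)=\frac1{2m}\sum_{k=0}^{2m-1}(-1)^kR_\ka(x-\varrho^ky).
\]
Put $\sigma(x)=(|\ka|+1/|x|)^m$ and $g(x,y)=\sum_k\big(\max(|x|,|y|)/|x-\varrho^ky|\big)^{d-3/2}$. The spherical means of $g$ in either variable are bounded.

\begin{lemma}\label{kernel}
Let $0<|y|\leq|x|=r$, $\ka\in\overline\Omega\setminus\{0\}$ and $j\leq n$.
\begin{enumerate}[\rm(a)]
\item $|\theta^jG_\ka(x,y)|\lesssim g(x,y)\,r^{2-d}\langle\ka r\rangle^{j+(d-3)/2}\,\sigma(x)/\sigma(y)$.
\item If $\ka\in\I\R$ and $r\geq\max(2|y|,1/|\ka|)$, then
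\[
\theta^jG_\ka(x,y)=(-\ka r)^j\e^{-\ka r}r^{2-d}(\ka r)^{\frac{d-3}2}\frac{\ka^m}{\sigma(y)}\Big(E+O\Big(\frac{\langle y\rangle^2}{|\ka|r}\Big)\Big),
\]
where $E=E(\ka,x/r,y)$ is bounded.
\item For $\rho\geq\max(1,r)$, $G_\ka(x,y)$ is an entire function of $(a,b)=((\ka\rho)^2,L(\ka\rho))$. For $|a|,|b|\leq1$ it is $O\big(g(x,y)r^{2-d}(|y|/r)^m\big)$.
\end{enumerate}
If $2|y|\leq1\leq r$ and the Taylor term of degree $m$ in $y$ is subtracted from $G_\ka$, then all bounds gain a factor $|y|$.
\end{lemma}

\begin{proof}
Except when $d=2$ and $j=|\alpha|=0$, we have
\[
|\theta^j\partial^\alpha R_\ka(x)|\lesssim|x|^{2-d-|\alpha|}\langle\ka x\rangle^{j+|\alpha|+(d-3)/2}.
\]
The alternating sum annihilates polynomials in $y$ of degree less than $m$. If $|y|\leq\min(r/2,1/|\ka|)$, then (a) follows from Taylor's formula with $|\alpha|=m$. Otherwise $\sigma(x)\asymp\sigma(y)$ and we take $\alpha=0$. In the exceptional case we use, for $\rho\leq2r$, that $|K_0(\ka\rho)|\lesssim|\ka\rho|^{-1/2}$ if $|\ka|r\geq1$, and $|K_0(\ka\rho)+\log(\ka r)|\lesssim(r/\rho)^{1/2}$ if $|\ka|r\leq1$.

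Part (b) follows in the same two cases from the large argument expansion of $K_{(d-2)/2}$ and $|x-y|=r-x\cdot y/r+O(|y|^2/r)$.

For (c), there are entire functions $A_1,A_2$ with
\[
R_\ka(x)=|x|^{2-d}A_1(\ka^2|x|^2)+\ka^{d-2}A_2(\ka^2|x|^2)\log(\ka|x|),
\]
where the logarithm is absent for odd $d$. Write $\log(\ka|x|)=\log(\ka\rho)+\log(|x|/\rho)$. The alternating sum of $A_2(\ka^2|x-\varrho^ky|^2)$ vanishes to order $m$ in each of $\ka x$ and $\ka y$. So $G_\ka=G^0(a)+bG^1(a)$ with $G^1=O(\rho^{-2\nu}r^m|y|^m)$. The bound for $G^0$ follows from (a) on $|a|=1$, and then from the maximum principle. The last assertion is proved identically with $|\alpha|=m+1$.
\end{proof}

\subsection{The multilinear estimate}
Let $B_1$ be the unit ball. Let $f(\ka)\in L^2(B_1)$ and bounded operators $T(\ka)$ on $L^2(B_1)$ be $L$-analytic. For small $\eta>0$ and $|x|,|y|\geq1$ put $\Theta^\eta(x)=\eta^{-m}G_\ka(x,\eta\,\cdot)\in L^2(B_1)$ and
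\[
\psi^\eta(x)=\langle\Theta^\eta(x),f(\eta\ka)\rangle,\qquad G^\eta(x,y)=G_\ka(x,y)-\eta^{2\nu}\langle\Theta^\eta(x),T(\eta\ka)\Theta^\eta(y)\rangle.
\]
For $\eta=0$ we take the limits. For $W_i(r\omega)=w_i(r)A_i(\omega)$, with $w_i\in\cX$ and $|A_i|\leq1$, define the function of $\ka$
\[
\cT^\eta_p(W_1,\dots,W_p)=\langle\psi^\eta,W_1G^\eta W_2\cdots G^\eta W_p\psi^\eta\rangle.
\]

\begin{proposition}\label{born}
For all $p\geq1$ and small $\eta\geq0$,
\[
\|\cT^\eta_p\|_\cY\leq C^p\prod_i\|w_i\|_\cX,\qquad\|\cT^\eta_p-\cT^0_p\|_\cY\leq\eta\,C^p\prod_i\|w_i\|_\cX.
\]
\end{proposition}

\begin{proof}
We split the integral over $x_1,\dots,x_p$ according to which point $x_i$ has the largest radius $r$. Let $r'$ be the maximum of $1$ and the other radii. Let $\Phi(\ka)$ be $r^{d-1}$ times the integral of $\psi^\eta(x_1)G^\eta(x_1,x_2)\cdots\psi^\eta(x_p)\prod_kA_k$ over all angles.

The kernel $G^\eta$ obeys Lemma \ref{kernel}. So does $\psi^\eta$, with $g$, $\sigma(y)$ and $|y|$ replaced by $1$. In (a) the quotient $\sigma(x)/\sigma(y)\leq1$ may be replaced by its inverse. For each factor we put in the numerator the variable that is nearer to $x_i$ along the chain. The product of the quotients then telescopes to $\sigma(x_i)^2$. We keep the term $r^{2-d}\langle\ka r\rangle^{(d-3)/2}$ in the two factors adjacent to $x_i$, and bound its analogue by a constant in the others. Integrating the angles from the ends of the chain inwards, we get
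\begin{align}\label{Phi1}
|\theta^j\Phi|\leq C^pr^{1-2\nu}\langle\ka r\rangle^{2\nu-1+j},\qquad j\leq n.
\end{align}
In the same way (c) shows that $r^{2\nu-1}\Phi$ is holomorphic in $((\ka r)^2,L(\ka r))$ and bounded by $C^p$ on the unit bidisc. Cauchy's estimates give
\begin{align}\label{Phi2}
\begin{aligned}
|\theta^j(\Phi-\Phi_\cJ)|&\leq C^pr^{1-2\nu}|\ka r|^M&&\text{if }|\ka|r\leq\tfrac12,\\
|\theta^j\Phi_\cJ|&\leq C^pr^{1-2\nu}|\ka r|^{M-3/4}&&\text{if }|\ka|r\geq\tfrac12.
\end{aligned}
\end{align}
We claim that for $0<|t|<1$ and $j\leq n$,
\begin{align}\label{Phi3}
|t|^{-M}\theta^j(\Phi-\Phi_\cJ)(\I t)=r^n\Big(E_j(t)\e^{-2\I tr}+O\big(C^pr'^2\langle tr\rangle^{-3/4}\big)\Big),
\end{align}
where $|E_j|\leq C^p$ and $E_j$ does not depend on $r$. For $j<n$ this follows from \eqref{Phi1} and \eqref{Phi2}, with $E_j=0$. Let $j=n$ and $r\geq\max(2r',1/|t|)$. If all derivatives fall on the two factors adjacent to $x_i$, we apply (b) to both, and this defines $E_n$. A derivative on another factor costs $\langle tr'\rangle$ instead of $|t|r$, so those terms belong to the error. For smaller $r$ we have $r'^2\langle tr\rangle^{-3/4}\gtrsim1$, and \eqref{Phi1}, \eqref{Phi2} suffice.

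Now multiply \eqref{Phi3} by $w_i(r)$ and integrate over $r>r'$. The result has $L^2(-1,1)$ norm at most $C^pr'^2\|w_i\|_\cX$. For the first term this is Plancherel's theorem. For the second, the kernel $\langle tr\rangle^{-3/4}$ is bounded on $L^2(0,\infty)$, by Schur's test with the weight $r^{-1/2}$. Also $\|\Phi_\cJ\|_\cJ+\sup_\Omega|\Phi|\leq C^pr^{n-3/4}$, and $\int|w_i|r^{n-3/4}\rd r\lesssim\|w_i\|_\cX$. Each remaining radial integral costs $\int|w_k|r^{d+1}\rd r\lesssim\|w_k\|_\cX$. This proves the first bound.

For the second bound we replace one factor at a time. By the last part of Lemma \ref{kernel}, the differences $\psi^\eta-\psi^0$ and $G^\eta-G_\ka$ obey the same estimates with a factor $\eta$.
\end{proof}

\subsection{The linear term}
Let $\cX_2$ be the subspace of $\cX$ of functions supported in $r\geq2$. Put $P(\zeta)=\zeta^{2\nu}K_\nu(\zeta)^2$, $\Psi=P-P_\cJ$ and
\[
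\cL w=\int w\,e_\nu^2\rd r=\int w(r)\,r^{1-2\nu}P(\ka r)\rd r.
\]
Both $e_\nu^2$ and $\partial_r(e_\nu^2)$ satisfy \eqref{Phi1}--\eqref{Phi3}. So $\cL:\cX\to\cY$ is bounded, and if $w^\delta$ is a standard mollification at scale $\delta<1$, then
\begin{align}\label{moll}
\|\cL w^\delta-\cL w\|_\cY\lesssim\delta\|w\|_\cX,\qquad w\in\cX_2.
\end{align}
All derivatives of $w^\delta$ are $O(r^{-n}\|w\|_\cX)$.

Let $\cG$ consist of the bounded holomorphic functions on $\Pi$, continuous on $\overline\Pi$, with $|t|^{-M}\theta^jf(\I t)\in L^2(\R)$ for $j\leq n$. By restriction, $\cG\subset\cY_0$.

\begin{lemma}\label{mellin}
Every $f\in\cG$ can be written as
\begin{align}\label{rep}
f(\ka)=\int_0^\infty w(r)\,r^{1-2\nu}\Psi(\ka r)\rd r,\qquad r^nw\in L^2(0,\infty).
\end{align}
In particular $\cG\subset\cL\cX_2+\operatorname{Ran}\mathcal K$ for a compact operator $\mathcal K$ with values in $\cY$.
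\end{lemma}

\begin{proof}
Let $M'=M-\frac12$. The function $f_1(u)=\e^{-M'u}f(\e^u)$ grows at most exponentially in the strip $|\im u|<\pi/2$, and its boundary values are in $H^n(\R)$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems, $\langle y\rangle^n\e^{\pi|y|/2}\widehat{f_1}(y)\in L^2(\R)$.

For $\ka>0$, \eqref{rep} says that $\ka^{-M'}f$ is a multiplicative convolution of $r^{n+1/2}w\in L^2(\mathrm dr/r)$ with $\zeta^{-M'}\Psi\in L^1(\mathrm d\zeta/\zeta)$. The multiplier is the continuation of the Mellin transform of $P$, namely
\[
\int_0^\infty\Psi(\zeta)\zeta^{-k-1}\rd\zeta=\frac{\sqrt\pi}4\,\frac{\Gamma(-\frac k2)\Gamma(\nu-\frac k2)\Gamma(2\nu-\frac k2)}{\Gamma(\nu+\frac12-\frac k2)},\qquad k=M'+\I y.
\]
It has no zeros on this line, and by Stirling's formula its modulus is $\asymp\langle y\rangle^{-n}\e^{-\pi|y|/2}$. This gives $w$, and \eqref{rep} extends to $\Pi$ by analyticity.

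The part $r>2$ of the integral lies in $\cL\cX_2+\cJ$, and $\dim\cJ<\infty$. The part $r<2$ defines a compact operator, because $r\mapsto r^{-M}\Psi(r\,\cdot)$ is bounded and continuous from $(0,2]$ to $\cY_0$.
\end{proof}

To pass from local functions to $\cG$ we solve a $\bar\partial$-equation. Let $Q=(\ka/(1+\ka))^kF$, where $k\geq M$, and $F$ is bounded and holomorphic in $\Pi$ and has $n$ bounded continuous derivatives on $\I\R$. Let $\chi\in C_c^\infty(\{|\ka|<1\})$ be locally constant near the zeros of $Q$ in $\overline\Pi$, and almost analytic in the sense that $\bar\partial\chi=O(|\re\ka|^{n+1})$. Put
\begin{align}\label{dbar}
\tilde f=\chi f-Q\cdot\Big(\frac1{\pi\ka}*\frac{\mathbf 1_\Pi f\,\bar\partial\chi}Q\Big).
\end{align}
The convolution is bounded and continuous, and it has $n$ bounded derivatives on $\I\R$. Hence $\tilde f\in\cG$ if $f\in\cY_0$, or if $f\in\cY$ and $\chi=0$ near $0$.

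\begin{lemma}\label{onto}
For $k\geq M$, the space $\cL\cX_2+\ka^k\cZ$ contains $\cY_0$.
\end{lemma}

\begin{proof}
Taking $F=1$ and $\chi=1$ near $0$ in \eqref{dbar} shows that $\cY_0\subset\cG+\ka^k\cZ$. By Lemma \ref{mellin}, the map $(w,g)\mapsto\cL w+\ka^kg$ is onto $\cY$ modulo the range of a compact operator. So its range is closed. Finally, $\ka^k\cZ$ is dense in $\cY_0$, since $(\ka/(\ka+\eps))^kf\to f$ in $\cY_0$.
\end{proof}

\section{Prescribing the eigenvalues}\label{S5}

We use Graves' theorem \cite{Gr} in the following form. Let $\Xi$ be a $C^1$ map between Banach spaces, with $\Xi(0)=0$ and $\Xi'(0)$ onto. If $\Xi_\eps\to\Xi$ in $C^1$ near $0$, then for small $\eps$ the map $\Xi_\eps$ has a zero, and these zeros tend to $0$.

\subsection{A function with the given zeros}
The next lemma is a version of the construction of Carleson \cite{Ca} and Taylor--Williams \cite{TW}.

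\begin{lemma}\label{F}
Let $(\ka_j)$ be bounded and satisfy \eqref{BC}. Then there is a bounded holomorphic function $F$ on $\Pi$ with zero sequence $(\ka_j)$, which is continuous on $\overline\Pi$, of class $C^n$ on $\I\R$, nonzero outside $\overline Z$, and holomorphic at $\infty$ with $F(\infty)=1$.
\end{lemma}

\begin{proof}
Let $\rho(t)=\min(1,\dist(\I t,Z))$. Let $I$ run over the maximal dyadic intervals with $|I|\leq\inf_I\rho$, and let $t_I$ be their centres. Then $\rho\asymp|I|$ on $I$, and $\sum_I|I|\log(1/|I|)<\infty$. Put
\[
F=\e^{-(4n+4)h}\prod_j\frac{\ka-\ka_j}{\ka+\bar\ka_j},\qquad h(\ka)=\sum_I\frac{|I|\log(1/|I|)}{\ka-\I t_I+|I|}.
\]
We have $\re h\geq0$ in $\Pi$, and $\re h(\I t)\geq\frac12\log(1/|I|)$ for $t\in I$. On $\I\R$, the $j$-th derivatives of $h$ and of the product are $O(\rho^{-2j})$ for $j\geq1$. Hence $F^{(j)}(\I t)=O(\rho(t)^2)$ for $j\leq n$, and the assertions follow.
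\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $(z_j)$ be admissible.

\emph{Step 1: reduction to a single $0$-mode.} Following an idea of Christiansen \cite{Ch}, we add to $U_0$ a potential of positive frequency. By Proposition \ref{core}(ii) there is $V_+=u_+(r)Y_{2m}$, $u_+\in C_c^\infty(0,\infty)$, with
\begin{align}\label{nondeg}
\langle\psi_-,V_+\psi_-\rangle\neq0.
\end{align}
After scaling, $U=U_0+V_+$ is supported in $B_1$.

By compactness, the cut-off operator $R_\ka$ has small norm on very negative frequencies. Since $U$ does not lower frequencies, every $\ka$-mode of $U$ has a lowest frequency. The corresponding component is a $\ka$-mode of $U_0$. Hence
\begin{align}\label{nomodes}
\text{all modes of $U$ have $\ka=0$ and lie in the sector.}
\end{align}
By \eqref{nondeg} the lowest component cannot be a multiple of $\psi_-$, since the equation at frequency $m$ would not be solvable. On frequencies above $m$, $1+R_0U$ is injective and therefore invertible. So the $0$-modes of $U$ are the multiples of one function $\psi_0=\psi_++(\text{higher frequencies})$.

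Choose $\xi\in C_c^\infty(B_1)$ of frequency $-m$ with $\langle\xi,\psi_+\rangle=1$, and let $U'=U+\xi\langle\xi,\cdot\rangle$. Pairing with $\psi_0$ shows that a $0$-mode $\psi$ of $U'$ has $\langle\xi,\psi\rangle=0$. It is then a multiple of $\psi_0$, which is impossible. So on the sector we may define the $L$-analytic families
\[
T=U'(1+G_\ka U')^{-1},\qquad f=\xi-TG_\ka\xi,
\]
and we use them in Proposition \ref{born}. Since $G_0f(0)=\psi_0$, the function $f(0)$ has only frequencies $\geq m$. Hence $\psi^0$ is a multiple of $(\partial_1+\I\partial_2)^mR_\ka$, that is,
\begin{align}\label{psi0}
\psi^0=c\,r^{-(d-1)/2}e_\nu(r)Y_m,
\end{align}
and $c\neq0$ by Proposition \ref{core}(ii).

\emph{Step 2: the determinant.} Let $U^\eta=\eta^{-2}U(\cdot/\eta)$. We consider $V=U^\eta+W$, where
\[
W=W_0+w^\delta(r)Y_{-2m}+v(r)Y_{-4m},\qquad W_0=w_0(r)Y_{2m}.
\]
Here $w_0\in C_c^\infty(2,3)$ is fixed, small, nonnegative and nonzero. The unknowns are small functions $w\in\cX_2$ and $v$, where $v$ ranges over a finite-dimensional subspace of $C_c^\infty(1,2)$. On the sector put
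\[
D(W)(\ka)=\eta^{-2\nu}\Big(1-\big\langle\xi,\big(-\Delta+U'+\eta^2W(\eta\,\cdot)+\eta^2\ka^2\big)^{-1}\xi\big\rangle\Big).
\]
The resolvent exists for $\ka\in\Omega$, because $|G^\eta|\lesssim g$ makes $|W|^{1/2}G^\eta|W|^{1/2}$ small by Schur's test. By the Weinstein--Aronszajn formula \cite[IV.6]{Ka}, the eigenvalues of $-\Delta+V$ in the sector with $\ka\in\Omega$ are given by the zeros of $D(W)$, with multiplicities. Expanding the resolvent and rescaling, we find
\[
D(W)=D(0)+\sum_{p\geq1}(-1)^{p-1}\cT^\eta_p(W,\dots,W).
\]
By Proposition \ref{born} this is a holomorphic map into $\cY$.

We next estimate $D_0=D(W_0)$. The potential $\tilde V_+=V_++\eta^2W_0(\eta\,\cdot)$ satisfies \eqref{nondeg} for small $\eta$. So \eqref{nomodes} holds for $U^\eta+W_0$. Let $\chi_\ka=(-\Delta+U_0+\ka^2)^{-1}\xi$. Counting frequencies in the rank one perturbation formula gives
\[
D_0(\ka)=\eta^{-2\nu}\big(1-\langle\chi_{\eta\ka},\tilde V_+\chi_{\eta\ka}\rangle\big)^{-1}.
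\]
By Proposition \ref{core}(i), $D_0$ has no zeros in $\overline\Omega\setminus\{0\}$.

At frequency $-m$, the family $1+G_\ka U_0$ is $L$-analytic and has a one-dimensional kernel at $0$. Since $\langle\xi,\psi_+\rangle\neq0$, the Schur complement formula gives $\chi_\ka=(\psi_-+o(1))/\Lambda_0(\ka)$ locally, with $\Lambda_0$ an $L$-analytic function. It is $O(L)$ by (iii). It is not identically zero by (i), so it has a leading term $c\,\ka^i\log^j\ka$. Hence there is $k\geq M+1$, independent of $\eta$, with
\begin{align}\label{D0}
|\ka|^k\lesssim_\eta|D_0(\ka)|\lesssim_\eta|\ka|^{4\nu-1}\quad\text{in }\Omega.
\end{align}
In particular $D_0\in\cY_0$.

\emph{Step 3: surjectivity.} Consider $\Xi(w,v,g)=D(W)-D_0-\ka^kg$ with $g\in\cZ$. By Proposition \ref{born}, $\Xi'(0)$ converges in norm as $\eta\to0$. In the limit, a variation $\dot W$ contributes $\int\dot W\psi^2$, where $\psi=\psi^0-G_\ka W_0\psi^0+\dots$. The components of $\psi^2$ of frequencies $2m$ and $4m$ are $(\psi^0)^2$ and $-2\psi^0G_\ka W_0\psi^0$. By \eqref{psi0} the limit is therefore
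\begin{align}\label{limit}
(w,v,g)\mapsto c_1\cL w^\delta+c_2\Big(\int w_0e_\nu e_{\nu+2m}\rd r\Big)\int v\,e_\nu\phi_{\nu+2m}\rd r-\ka^kg,
\end{align}
with $c_1c_2\neq0$. The factor in brackets does not vanish at $\ka=0$.

We have $e_\nu\phi_{\nu+2m}=r^{1+2m}S(\ka r)$ for an $L$-analytic function $S$. Use \eqref{prod} and $K_\nu=\pi(I_{-\nu}-I_\nu)/(2\sin\pi\nu)$, passing to the limit if $\nu$ is an integer. This shows that in $S(\zeta)$ every $\zeta^{2j}L(\zeta)$ has a nonzero coefficient. So does $\zeta^{2j}$, for all $j$ if $d$ is odd and for $j<\nu$ if $d$ is even. We may prescribe finitely many moments $\int vr^i\rd r$ and $\int vr^i\log r\rd r$ freely. Since $\log(\ka r)=\log\ka+\log r$, each monomial of $\cJ$ is thus the leading term at $\ka=0$ of the middle term in \eqref{limit}, for a suitable $v$. We let $v$ range over the span of these finitely many functions. Then the middle term is onto $\cY/\cY_0$.

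By Lemma \ref{onto}, the map \eqref{limit} is onto if $w^\delta$ is replaced by $w$. Surjectivity is an open condition. Using \eqref{moll} we fix first $\delta$ and then $\eta$ so small that $\Xi'(0)$ is onto.

\emph{Step 4: the eigenvalues near $0$.} Let $F$ be as in Lemma \ref{F}, let $F_\eps(\ka)=F(\ka/\eps)$, and put
\[
\Xi_\eps(w,v,g)=D(W)-F_\eps\cdot(D_0+\ka^kg).
\]
We have $|\theta^j(F_\eps-1)|\lesssim\min(1,\eps/|\ka|)$ on $\I\R$ for $j\leq n$, and on $\overline\Pi$ for $j=0$. So $(F_\eps-1)D_0\to0$ in $\cY_0$, and multiplication by $(F_\eps-1)\ka^k$ has norm $O(\eps)$ from $\cZ$ to $\cY_0$. Thus $\Xi_\eps\to\Xi$ in $C^1$. Graves' theorem gives $(w_\eps,v_\eps,g_\eps)\to0$ with
\[
D(W_\eps)=F_\eps\cdot(D_0+\ka^kg_\eps).
\]
By \eqref{D0} the second factor has no zeros in $\Omega$ for small $\eps$. So the eigenvalues of $V_\eps=U^\eta+W_\eps$ in the sector, of modulus less than $1$, are exactly $(\eps^2z_j)$.

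\emph{Step 5: there are no others.} Suppose that along a sequence $\eps\to0$ there is an eigenfunction $\psi_\eps$, with eigenvalue $-\ka_\eps^2$, such that either $|\ka_\eps|\geq1$ or $\psi_\eps$ is orthogonal to the sector. The $\ka_\eps$ are bounded \cite{F1}, so we may assume $\ka_\eps\to\ka_0$. Normalize $\sup\langle x\rangle^{-1}|\psi_\eps|=1$. We have $\psi_\eps=-R_{\ka_\eps}V_\eps\psi_\eps$, and $\langle x\rangle^n(V_\eps-U^\eta-W_0)\to0$ uniformly. By the Arzel\`a--Ascoli theorem, a subsequence converges in the weighted norm to a $\ka_0$-mode of $U^\eta+W_0$.

If $d=2$ and $\ka_0=0$, we apply this argument to the kernel $R_\ka+\frac1{2\pi}\log\ka=O(1+|\log|x||)$. It shows that $\log\ka_\eps\int V_\eps\psi_\eps$ is bounded. The limit $\psi$ therefore satisfies $\int(U^\eta+W_0)\psi=0$, so it is bounded and is again a mode.

In every case we contradict \eqref{nomodes}. Hence for small $\eps$ the potential $\eps^{-2}V_\eps(\cdot/\eps)$ has eigenvalue sequence $(z_j)$. It is smooth, and all its derivatives are $O(|x|^{-n})$. \qed

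\subsection{Proof of Theorem \ref{radial}}
After scaling, there is $\ka_0>0$ with
\[
\overline Z\subset\mathcal N:=\{\ka_0<|\ka|<1,\ |\arg\ka+\pi/4|<\pi/3\}.
\]
We work in degree $m$ and take $V=u+w^\delta$, with $u\in C_c^\infty(\frac12,1)$ and $w\in\cX_2$ small.

\emph{The exterior.} Use Proposition \ref{born} with $\eta=0$ and $\psi^0=r^{-(d-1)/2}e_\nu Y$, where $Y$ is the normalized real part of $Y_m$. It shows that the decaying solution has the Cauchy data of $e_\nu-\mathcal S(w)\phi_\nu$ at $r=1$, where
\[
\mathcal S(w)=\sum_{p\geq1}(-1)^{p-1}\cT^0_p(w^\delta,\dots,w^\delta)\in\cY,\qquad\mathcal S'(0)w=\cL w^\delta.
\]
Let $\mathcal I\subset\cY$ be the closed subspace of functions that vanish at $(\ka_j)$ with multiplicities. We claim that $\cL:\cX_2\to\cY/\mathcal I$ is onto. Use \eqref{dbar} with $F$ from Lemma \ref{F}, and with $\chi$ supported in $\mathcal N$ and equal to $1$ near $\overline Z$. This gives $\cY=\cG+\mathcal I$, so the range is closed by Lemma \ref{mellin}.

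Suppose that $\mathfrak l\in\cY^*$ annihilates $\mathcal I$ and $\cL\cX_2$. Then $\mathfrak l(P(r\,\cdot))=0$ for $r>2$, and by analyticity for all $r>0$. So $\mathfrak l(P_\cJ(r\,\cdot))=-\mathfrak l(\Psi(r\,\cdot))=O(r^M)$ as $r\to0$. The left side is a combination of $r^i$ and $r^i\log r$ with $i<M$, so both sides vanish. By \eqref{rep}, $\mathfrak l$ annihilates $\cG$, and thus $\mathfrak l=0$. This proves the claim. By \eqref{moll} and Graves' theorem, for small $\delta$ the map $\mathcal S$ attains all small values in $\cY/\mathcal I$.

\emph{The interior.} Write the data of the regular solution at $r=1$ as a multiple of those of $e_\nu-h\phi_\nu$. We show that $\sup_{\mathcal N}|h|$ can be made arbitrarily small, by imitating a perfectly matched layer \cite{Be}.

Let $q_0(r)=(\nu^2-\frac14)/r^2$. Let $p$ and $q_1$ be smooth on $[\frac12,1]$, with $p$ zero-free, and with $p=1$, $q_1=q_0$ near the ends. For $u=(\sqrt p)''/\sqrt p+q_1/p-q_0$, the substitution $\varphi=\sqrt p\,y$ gives
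\[
(py')'=(q_1+\ka^2p)y.
\]
Let $A>0$, $\gamma=-2A\e^{\I\pi/4}$ and $\tilde r=1+\gamma(r-1)$. Choose $p_1$ with $p_1+1/p_1=2\gamma$. Let $p$ oscillate faster and faster between $p_1$ and $1/p_1$, so that $p$ and $1/p$ stay bounded and both converge weakly to $\gamma$. Let $q_1\to\gamma q_0(\tilde r)$ boundedly. The solutions $(y,py')$ then converge, uniformly for $|\ka|\leq1$, to solutions $(y,\mathrm dy/\mathrm d\tilde r)$ of the free equation in the complex variable $\tilde r$.

The data at $\tilde r_0=1+A\e^{\I\pi/4}$ are those of $\phi_\nu$ at $r=\frac12$. Their logarithmic derivative is close to $2\nu+1$, and so stays away from $\pm\ka$. In the limit we therefore have $h=O(\e^{-2\ka\tilde r_0})$. This tends to $0$ uniformly on $\mathcal N$ as $A\to\infty$.

\emph{Conclusion.} Formula \eqref{dbar} applied to $h$ gives $\tilde h\in\cY$ with $\|\tilde h\|_\cY\lesssim\sup_{\mathcal N}|h|$, such that $\tilde h-h$ vanishes at $(\ka_j)$. Choose $u$ so that $\tilde h$ is small, and then $w$ with $\mathcal S(w)-\tilde h\in\mathcal I$. The Wronskian of the regular and the decaying solution is a multiple of $\mathcal S(w)-h$, so it vanishes at $(\ka_j)$ with multiplicities. Hence the eigenvalue sequence of $V$ contains $(z_j)$. \qed

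\begin{thebibliography}{99}

\bibitem{BEG} J. Behrndt, A. F. M. ter Elst, F. Gesztesy, \emph{The generalized Birman--Schwinger principle}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{BG} Yu. Belov, P. Gubkin, \emph{Resonances sets of Schr\"odinger operators}, arXiv:2602.04828.

\bibitem{Be} J.-P. B\'erenger, \emph{A perfectly matched layer for the absorption of electromagnetic waves}, J. Comput. Phys. 114 (1994).

\bibitem{Bo} S. B\"ogli, \emph{Schr\"odinger operator with non-zero accumulation points of complex eigenvalues}, Comm. Math. Phys. 352 (2017).

\bibitem{BC} S. B\"ogli, J.-C. Cuenin, \emph{Counterexample to the Laptev--Safronov conjecture}, Comm. Math. Phys. 398 (2023).

\bibitem{BPST} N. Burq, F. Planchon, J. G. Stalker, A. S. Tahvildar-Zadeh, \emph{Strichartz estimates for the wave and Schr\"odinger equations with potentials of critical decay}, Indiana Univ. Math. J. 53 (2004).

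\bibitem{Ca} L. Carleson, \emph{Sets of uniqueness for functions regular in the unit circle}, Acta Math. 87 (1952).

\bibitem{Ch} T. Christiansen, \emph{Schr\"odinger operators with complex-valued potentials and no resonances}, Duke Math. J. 133 (2006).

\bibitem{Cu} J.-C. Cuenin, \emph{Schr\"odinger operators with complex sparse potentials}, Comm. Math. Phys. 392 (2022).

\bibitem{CK} J.-C. Cuenin, S. Keedle-Isack, \emph{Bounds for eigenvalue sums of Schr\"odinger operators with complex radial potentials}, arXiv preprint (2024).

\bibitem{EG} I. Egorova, L. Golinskii, \emph{On limit sets for the discrete spectrum of complex Jacobi matrices}, Mat. Sb. 196 (2005).

\bibitem{F1} R. L. Frank, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials}, Bull. Lond. Math. Soc. 43 (2011).

\bibitem{F3} R. L. Frank, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. III}, Trans. Amer. Math. Soc. 370 (2018).

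\bibitem{FSa} R. L. Frank, J. Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. 139 (2017).

\bibitem{FSi} R. L. Frank, B. Simon, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. II}, J. Spectr. Theory 7 (2017).

\bibitem{Gr} L. M. Graves, \emph{Some mapping theorems}, Duke Math. J. 17 (1950).

\bibitem{Gu} S. Guti\'errez, \emph{Non trivial $L^q$ solutions to the Ginzburg--Landau equation}, Math. Ann. 328 (2004).

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{KRS} C. E. Kenig, A. Ruiz, C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987).

\bibitem{KL} Y. Kwon, S. Lee, \emph{Sharp resolvent estimates outside of the uniform boundedness range}, Comm. Math. Phys. 374 (2020).

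\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{Pa} B. S. Pavlov, \emph{On a non-selfadjoint Schr\"odinger operator. I, II}, Probl. Math. Phys. 1 (1966) and 2 (1967).

\bibitem{TW} B. A. Taylor, D. L. Williams, \emph{Zeros of Lipschitz functions analytic in the unit disc}, Michigan Math. J. 18 (1971).

\end{thebibliography}
\end{document}
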